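\documentclass[11pt,centertags]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4}
\numberwithin{equation}{section}
\def\mb{\mathbb}
\def\mc{\mathcal}
\def\o{\overline}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{Locally symmetric varieties with partially ample boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the coherent cohomological dimension of every arithmetic quotient of a bounded symmetric domain is its dimension minus the rational rank of the group. This is the coherent counterpart of a theorem of Borel and Serre. For a rationally simple group, the boundary of a suitable toroidal compactification supports a $q$-ample divisor, where $q$ is the same number. As applications, we obtain a Lefschetz theorem for the boundary, the convergence of formal modular forms for all groups of rational rank at least two, and a bound for complete subvarieties which persists modulo almost all primes.
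\end{abstract}
\maketitle

\section*{Introduction}

Let $G$ be a connected adjoint semisimple group over $\mb Q$ whose symmetric space $D$ is a bounded symmetric domain, and let $\Gamma\subset G(\mb Q)\cap G(\mb R)^+$ be an arithmetic subgroup. Then $X=\Gamma\backslash D$ is Zariski open in its Baily--Borel compactification $X^*$ \cite{BB}. Throughout, $n=\dim X$ and $r=\operatorname{rank}_{\mb Q}G$. The topological size of $X$ has been known since 1973.

\begin{thm}[{Borel--Serre \cite[\S 11.4]{BS}}]\label{thmBS}
If $\Gamma$ is torsion free, then it is a duality group of dimension $2n-r$, whose dualizing module is the top reduced homology of the rational Tits building of $G$.
\end{thm}

The corresponding algebraic invariant is the \emph{coherent cohomological dimension} $\cd X$, the largest $i$ such that $H^i(X,\mc F)\neq0$ for some coherent algebraic sheaf $\mc F$.

\begin{problem}\label{prob}
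Determine $\cd X$.
\end{problem}

This question was raised for Siegel modular varieties by S. Grushevsky \cite{Gru}. Lichtenbaum's theorem gives $\cd X\leq n-1$ when $r\geq1$. The next bound, $\cd X\leq n-2$, already forces formal modular forms to converge. For Siegel modular varieties it was obtained by J. H. Bruinier and M. Raum \cite{BR2} in genus $2$, $3$, $4$, and by H. Fan \cite{Fan} in every genus at least two. Convergence theorems for formal series were also proved in \cite{BR1}, by A. Pollack \cite{Pol} on tube domains, and by M. Raum \cite{Rau} for Hermitian modular forms. These theorems concern sections rather than higher cohomology. We solve Problem \ref{prob} for all groups.

\begin{thm}\label{thmA}
For every $G$ and $\Gamma$ as above, $\cd X=n-r$.
\end{thm}

For example, $\cd X=17$ for the period spaces of polarized K3 surfaces, $\cd X=dg(g+1)/2-g$ for Hilbert--Siegel varieties of genus $g$ over a totally real field of degree $d$, and $\cd X=24$ for groups of type $E_7$ and rational rank three.

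Recall that a Cartier divisor $B$ on a projective variety $Y$ is \emph{$q$-ample} if, for each coherent sheaf $\mc F$, one has $H^i(Y,\mc F(tB))=0$ for $i>q$ and $t\gg0$. We deduce the upper bound in Theorem \ref{thmA} from the following stronger result.

\begin{thm}\label{thmB}
Suppose that $G$ is $\mb Q$-simple, $r\geq1$ and $\Gamma$ is neat. Then $X$ has a projective toroidal compactification $Y$ whose boundary is the support of an effective $(n-r)$-ample Cartier divisor $B$.
\end{thm}

Theorem \ref{thmBS} alone gives no upper bound for $\cd X$, since even a Stein algebraic surface need not be affine. Moreover, $B$ is negative along the fibers of $\pi:Y\to X^*$, and we have no metric of the required signature on $\mc O(B)$.

Our use of Serre duality parallels the proof by H. Feng, K. Liu and X. Wan \cite{FLW} that a bundle $E$ of positive Kobayashi curvature is ample. There too, the line bundle $\mc O_{P(E)}(-1)$ is negative along the fibers. It is partially ample by the Andreotti--Grauert theorem. Serre duality turns this into low degree vanishing for the direct images of $\mc O_{P(E)}(m)$, and the conclusion is tested on line bundles. We use the same duality with $Y\to X^*$ in place of the projective bundle:
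\begin{align}\label{dual}
H^{n-j}(Y,K_Y\otimes \pi^*L^{-k}(tB))^*\cong H^j(X^*,\pi_*\mc O(-tB)\otimes L^k).
\end{align}
Here $L$ is the line bundle of modular forms and $K_Y$ is the dualizing sheaf.

We pass between partial ampleness and low degree vanishing in both directions, by induction on $r$. The successive quotients of the sheaves $\pi_*\mc O(-tB)$ are built from Jacobi forms on the boundary components (Proposition \ref{res}). Theorem \ref{thmB} for these components makes their low degree cohomology vanish (Proposition \ref{van}). By (\ref{dual}), the cohomology of $X$ in degrees greater than $n-r$ then grows at most like $k^n$. Such growth produces a holonomic $\mathscr D$-module. The Hecke correspondences force it to be a flat bundle, and Theorem \ref{thmBS} forces it to be zero.

Filtering modular forms by their order at the boundary is familiar from \cite{BR1,Pol}. The variety $Y$ generalizes the perfect cone compactification studied by N. Shepherd-Barron \cite{SB}. The use of connections and $\mathscr D$-modules to control cohomological dimension goes back to A. Ogus \cite{Og} and G. Lyubeznik \cite{Lyu}.

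We give two applications.

\begin{cor}\label{corA}
Let $\Gamma$ be neat, let $\o X$ be a smooth projective compactification of $X$, and let $\widehat X$ be its formal completion along $\o X\setminus X$. For every vector bundle $E$ on $\o X$, the map $H^j(\o X,E)\to H^j(\widehat X,\widehat E)$ is bijective for $j\leq r-2$ and injective for $j=r-1$. In particular, if $r\geq2$, every formal modular form along the boundary is a modular form.
\end{cor}

\begin{cor}\label{corB}
A complete subvariety of $X$ has codimension at least $r$. This bound and the inequality $\cd\leq n-r$ also hold for almost all reductions of $X$ to positive characteristic.
\end{cor}

Section \ref{sec1} describes the boundary and the sheaves of Jacobi forms. Theorems \ref{thmA} and \ref{thmB} are proved in Section \ref{sec2}, and the corollaries in Section \ref{sec3}.

\section{Locally symmetric varieties}\label{sec1}

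Until the proof of Theorem \ref{thmA}, we assume that $G$ is $\mb Q$-simple, $r\geq1$ and $\Gamma$ is neat. Then $X$ is smooth and $K_X$ extends to an ample line bundle $L$ on $X^*$ \cite[Proposition 3.4]{Mum}. We also write $L$ for its pullbacks.

All boundary components are rational, and $D$ counts as one of them. They fall into finitely many $\Gamma$-orbits. We write $F'\leq F$ if $F'\subset\o F$. The \emph{depth} of $F$ is the length of a maximal chain from $D$ to $F$, and $r_F=r-\operatorname{depth}F$.

Let $W_F$ be the unipotent radical of the normalizer of $F$, and let $U_F$ be its center, identified with its Lie algebra. The group $W_F/U_F$ is abelian. The space $U_F$ contains the lattice $\Lambda_F=\Gamma\cap U_F$ and an open homogeneous cone $C_F$, with open dual cone $C_F^*$. We use the following facts from \cite[Chapters II and III]{AMRT} and \cite{BB}.

\begin{description}
\item[B1)] Let $D(F)=U_{F,\mb C}D$, inside the compact dual, and write the action of $U_{F,\mb C}$ additively. A rational Levi subgroup gives a real analytic decomposition
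$$D(F)=W_F\times F\times U_F,\qquad x=(w,\pi_F(x),\Phi_F(x)),$$
with $D=\Phi_F^{-1}(C_F)$. The group $W_F$ translates the first factor, $iU_F$ translates the third, and the Levi subgroup acts on each factor. The map $\pi_F$ is holomorphic, and the slices $\{w\}\times F\times\{u\}$ are complex submanifolds. The Levi subgroup contains a group $G_F^h$ which centralizes $U_F$ and is transitive on $F$, and a group $G_F^\ell$ which fixes $F$ pointwise and is transitive on $C_F^*$.

\item[B2)] The cones $C_F$ with $F\geq F'$ are exactly the rational faces of $C_{F'}$. They form a projective geometry, so joining a face with a face of depth one raises its depth by at most one. Their union contains all rational points of $\o{C_{F'}}$, and is the convex cone generated by the faces of depth one. A rational boundary point of $C_{F'}^*$ vanishes on a face of depth one.

\item[B3)] Let $\Gamma_F$ be the subgroup of $\Gamma$ which normalizes $F$ and centralizes $U_F$. It acts on $F$, with kernel $\Gamma\cap W_F$, through a neat arithmetic subgroup of a group of rational rank $r_F$. This group is $\mb Q$-simple if $r_F\geq1$. With $X_F=\Gamma_F\backslash F$, the natural map $X_F^*\to X^*$ is finite.

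\item[B4)] The stabilizer $\Gamma_\tau$ of a point $\tau\in F'$ fixes $F'$ pointwise and acts on $C_{F'}$ through an arithmetic group. For $F\geq F'$, $e\in C_{F'}$, a neighborhood $O$ of $\tau$ in $F'$ and $\rho>0$, put
$$N_F(O,\rho)=\{x\in D(F'):\pi_{F'}(x)\in O,\ \Phi_{F'}(x)\in\rho e+C_{F'}+U_F\}.$$
These sets are unions of fibers of $\pi_F$. Their images in $X_F$ are the traces of a neighborhood basis of the point of $X_F^*$ defined by $\tau$. For small $O$ and large $\rho$, all identifications in them under $\Gamma_F$ come from $\Gamma_F\cap\Gamma_\tau$.

\item[B5)] Regard $F'<F$ as a boundary component of $F$. Then $\pi_F$ carries translation by $u\in U_{F',\mb C}$ to a translation $\bar u$ for $F$. The linear map $u\mapsto\bar u$ respects the lattices and the closed cones, and $\bar u\neq0$ for $u\in\o{C_{F'}}\setminus U_F$. If $r_{F'}=r_F-1$, each rational point of the cone of $F'$ in $F$ equals $\bar\xi$ for a rational $\xi\in\Lie G_F^h$ lying in a face of $C_{F'}$ of depth one.
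\end{description}

\begin{defn}
Let $\Sigma_F$ be the set of points of $\Lambda_F$ lying in faces of $C_F$ of depth one. For $T\in U_F^*$, put
$$\mu(T)=\inf_{\xi\in\Sigma_F}\la T,\xi\ra,$$
with $\mu=\infty$ if $F=D$. A \emph{pair} $(F,M)$ consists of a boundary component $F$ and $M\in\Lambda_F^*$ with $\mu(M)\geq1$. For $\kappa\geq1$, it is \emph{$(m,\kappa)$-balanced} if $\mu(M)\geq m$ and the $\xi\in\Sigma_F$ with $\la M,\xi\ra\leq\kappa m$ do not all lie in the closure of a proper rational face.
\end{defn}

By B2), the condition $\mu(M)\geq1$ means that $M\in C_F^*$. The stabilizer of a pair therefore acts on $U_F$ through a finite group, and equals $\Gamma_F$ by neatness.

Let $\Delta$ be the image of $\Gamma_\tau$ in $GL(U_F)$, for $\tau\in F$. By \cite[Chapter II, \S4]{AMRT}, there is a rational polyhedral cone $\Pi\subset\o{C_F^*}$ with $C_F^*\subset\Delta\Pi$. Fix $e\in C_F$ and a norm on $U_F^*$.

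\begin{lemma}\label{red}
\begin{itemize}
\item[(i)] There is $c$ with $\la T,e\ra\leq c\la\gamma T,e\ra$ for all $T\in\Pi$ and $\gamma\in\Delta$.
\item[(ii)] There is $e^*\in C_F^*$ with $T-\mu(T)e^*\in\o{C_F^*}$ for all $T\in\Pi$.
\item[(iii)] For each $\kappa$ there is $\kappa'$ such that every $(m,\kappa)$-balanced pair $(F,M)$ has a $\Delta$-translate with $|M|\leq\kappa'm$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $R_i$ be nonzero lattice vectors generating $\Pi$. The numbers $\la\gamma R_i,e\ra$ have a positive lower bound, which gives (i).

For each set $I$ with $\sum_{i\in I}R_i\notin C_F^*$, choose $\xi_I\in\Sigma_F$ annihilated by the $R_i$, $i\in I$. Choose $\epsilon>0$ with $\epsilon\sum_i\la R_i,\xi_I\ra<1$ for all these $I$. Let $T=\sum a_iR_i$ with $a_i\geq0$ and $\mu(T)=1$. Then $I=\{i:a_i>\epsilon\}$ is not one of these sets, since otherwise $\la T,\xi_I\ra<1$. Thus $T$ dominates one of finitely many interior points $\epsilon\sum_{i\in I}R_i$, and (ii) follows.

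For (iii), move $M$ into $\Pi$. By (ii), the $\xi$ with $\la M,\xi\ra\leq\kappa m$ lie in the finite set $\{\xi\in\Sigma_F:\la e^*,\xi\ra\leq\kappa\}$. Their sum $y$ is one of finitely many points of $C_F$, and $\la M,y\ra=O(m)$. This bounds $|M|/m$.
\end{proof}

By (ii), the set $\{T\in C_F^*:\mu(T)\geq1\}$ is a core in the sense of \cite[Chapter II, \S5]{AMRT}. It is defined by an invariant set of lattice points. By loc.\ cit., the cones over the faces of the convex hulls of the $\Sigma_F$ form an admissible family of rational polyhedral decompositions. Let
$$\pi:Y\to X^*$$
be the associated toroidal compactification. It has toric singularities, so it is normal and Cohen--Macaulay.

The prime divisors of the reduced boundary $\partial Y$ correspond to the orbits of vertices of these hulls. The piecewise linear function equal to $1$ at the vertices is a polarization function. Hence $Y$ is projective and $-\partial Y$ is $\mb Q$-Cartier and $\pi$-ample \cite[Chapter IV, \S2]{AMRT}. We fix a Cartier multiple $B=b\,\partial Y$ and an integer $a$ such that $A=L^a(-B)$ is very ample and $R^i\pi_*\mc O(-tB)=0$ for all $i,t\geq1$. Serre duality then gives (\ref{dual}).

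Let $(F,M)$ be a pair. A holomorphic function $f$ on $\pi_F^{-1}(O)$ has \emph{index $M$} if $f(x+u)=\exp(2\pi i\la M,u\ra)f(x)$ for $u\in U_{F,\mb C}$. The $\Gamma_F$-invariant functions of index $M$ are theta functions on a family of polarized abelian varieties, and form a vector bundle $\mc V_M$ on $X_F$. Near a boundary point $\tau\in F'$, a section of $\mc V_M$ has a Fourier--Jacobi expansion
\begin{align}\label{FJ}
f=\sum_T\varphi_T,\qquad T\in\Lambda_{F'}^*,\quad T|_{U_F}=M.
\end{align}
Here $\varphi_T$ has index $T$, and the series converges normally on some $N_F(O,\rho)$.

\begin{defn}
For $1\leq m\leq\mu(M)$, let $\mc J_m(F,M)$ be the analytic sheaf on $X_F^*$ of sections of $\mc V_M$ whose expansions (\ref{FJ}) at boundary points contain only terms with $\mu(T)\geq m$. We use the same symbol for its direct image on $X^*$, which has the same cohomology.
\end{defn}

A term of index $T$ vanishes to order $\la T,\xi\ra$ along the divisor of a vertex $\xi$. Hence
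\begin{align}\label{ideal}
\mc J_{bt}(D,0)=\pi_*\mc O(-tB).
\end{align}

We give $\mc V_M$ the metric $\|f\|^2(x)=\int_{(\Gamma\cap W_F)\backslash W_F}|f(w,x,0)|^2dw$. The slices in B1) play the role of the horizontal directions in \cite{FLW}. The theta line bundles are flat along them, and this has the following classical consequence.

\begin{lemma}\label{curv}
For a local holomorphic section $f$, the function $\log\|f\|$ is plurisubharmonic. The curvature of $\mc V_M$ is the identity times an invariant $(1,1)$-form on $F$ which is independent of $M$.
\end{lemma}
\begin{proof}
The slices are complex, so $f\mapsto f(\cdot,x,0)$ embeds the pullback of $\mc V_M$ to $F$ holomorphically in the trivial bundle with fiber $L^2((\Gamma\cap W_F)\backslash W_F)$. This proves the first assertion.

By the Stone--von Neumann theorem, the part of this Hilbert space with central character $\exp(2\pi iM)$ is a multiple of one irreducible representation $H_M$ of $W_F$. The fiber of $\mc V_M$ at $x$ consists of the vectors killed by the elements of $(\Lie W_F)_{\mb C}$ which are of type $(0,1)$ at $(1,x,0)$. In $H_M$ these vectors form a line, the vacuum line of the Fock model. So $\mc V_M$ pulls back to an orthogonal sum of copies of one Hermitian line bundle. An element $g$ of the Levi subgroup carries this construction for $(M,x)$ to that for $(gM,gx)$. Now use the transitivity of $G_F^h$ and $G_F^\ell$.
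\end{proof}

Next we describe stalks. Let $\mathfrak S$ be a $\Gamma$-set with finitely many orbits. Let $\alpha\mapsto(F_\alpha,M_\alpha)$ be an equivariant map from $\mathfrak S$ to pairs with $\mu(M_\alpha)\geq m$, injective on each orbit. Put $\mc J_m(\mathfrak S)=\bigoplus_{\alpha\in\Gamma\backslash\mathfrak S}\mc J_m(F_\alpha,M_\alpha)$. Fix $\tau\in F'$ and $e\in C_{F'}$, and let $|\varphi|_O$ be the supremum of $|\varphi|$ on $W_{F'}\times O\times\{0\}$.

\begin{lemma}\label{stalk}
The stalk of $\mc J_m(\mathfrak S)$ at the image of $\tau$ consists of the germs of $\Gamma_\tau$-equivariant families $(\varphi_{\alpha,T})$ of the following kind. The indices satisfy
$$F_\alpha\geq F',\qquad T\in\Lambda_{F'}^*,\qquad T|_{U_{F_\alpha}}=M_\alpha,\qquad \mu(T)\geq m,$$
each $\varphi_{\alpha,T}$ has index $T$ on $\pi_{F'}^{-1}(O)$, and
\begin{align}\label{growth}
|\varphi_{\alpha,T}|_O\leq c\exp(c\la T,e\ra),
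\end{align}
with $O$ and $c$ independent of $(\alpha,T)$.
\end{lemma}
\begin{proof}
The points of $\coprod_{\Gamma\backslash\mathfrak S}X_{F_\alpha}^*$ over the image of $\tau$ correspond to the finitely many $\Gamma_\tau$-orbits of those $\alpha$ with $F_\alpha\geq F'$. By B4), a germ is thus an equivariant family of functions $f_\alpha$ on sets $N_{F_\alpha}(O,\rho_\alpha)$.

Assume (\ref{growth}). At a point with $\Phi_{F'}\in\rho e+C_{F'}+u$, where $u\in U_{F_\alpha}$, we have
$$|\varphi_{\alpha,T}|\leq c\exp\big((c-2\pi\rho)\la T,e\ra-2\pi\la M_\alpha,u\ra\big).$$
So $\sum_T\varphi_{\alpha,T}$ converges normally on $N_{F_\alpha}(O,\rho)$ if $2\pi\rho>c$. Its expansions at nearby boundary points arise by grouping terms according to a restriction of $T$, which does not decrease $\mu$. Hence the family defines a germ.

Conversely, take a germ and shrink $O$. Each $f_\alpha$ is bounded on $W_{F'}\times O\times\{2\rho_\alpha e\}$, which gives (\ref{growth}) with a constant depending on $\alpha$. There is $c_0$ such that each $C_{F_\alpha}$ is the face spanned by vectors $\xi\in\Sigma_{F_\alpha}$ with $\la M_\alpha,\xi\ra\leq c_0$. If $T\in\Pi$, these vectors lie in a fixed finite set by Lemma \ref{red}(ii). This leaves finitely many possibilities for $F_\alpha$, for $M_\alpha$, and hence for $\alpha$. So (\ref{growth}) holds uniformly for $T\in\Pi$. The norm $|\cdot|_O$ is $\Gamma_\tau$-invariant, and the general case follows from Lemma \ref{red}(i).
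\end{proof}

\begin{prop}\label{res}
Let $(F,M)$ be $(l,\kappa)$-balanced, with $1\leq l<\mu(M)$. There is an exact sequence on $X^*$
$$0\to\mc J_{l+1}(F,M)\to\mc J_l(F,M)\to\mc C^0\to\mc C^1\to\cdots,$$
where $\mc C^p$ is a finite sum of sheaves $\mc J_l(F_1,M_1)$, with $(F_1,M_1)$ an $(l,\kappa)$-balanced pair and $r_F-p-1\leq r_{F_1}<r_F$.
\end{prop}
\begin{proof}
Let $\mathfrak S_p$ be the set of tuples $(F_0,M_0;F_1,M_1;\xi_0,\dots,\xi_p)$ such that
\begin{itemize}
\item $(F_0,M_0)$ is a $\Gamma$-translate of $(F,M)$;
\item $(F_1,M_1)$ is a pair with $F_1\leq F_0$, $M_1|_{U_{F_0}}=M_0$ and $\mu(M_1)=l$;
\item $\xi_i\in\Sigma_{F_1}$, $\la M_1,\xi_i\ra=l$, and $C_{F_1}$ is the face spanned by $C_{F_0}$ and the $\xi_i$.
\end{itemize}
The pair $(F_1,M_1)$ is $(l,\kappa)$-balanced. Since $\mu(M)>l$, no $\xi_i$ lies in $U_{F_0}$, and B2) gives the inequalities for $r_{F_1}$. By Lemma \ref{red}(iii), the pairs $(F_1,M_1)$ form finitely many orbits. Each occurs in finitely many tuples, because only finitely many $\xi$ satisfy $\la M_1,\xi\ra\leq\kappa l$. The stabilizer of a tuple is $\Gamma_{F_1}$. So we may put $\mc C^p=\mc J_l(\mathfrak S_p)$.

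The map to $\mc C^0$ takes the Fourier--Jacobi coefficient of index $M_1$. The later maps are the alternating sums of the analogous coefficient maps attached to the omission of one $\xi_i$.

By Lemma \ref{stalk}, a germ of $\mc C^p$ is a family indexed by $(F_0,M_0)$, an extension $T$ of $M_0$ with $\mu(T)=l$, and $p+1$ elements of the finite nonempty set $\{\xi\in\Sigma_{F'}:\la T,\xi\ra=l\}$. For fixed $(F_0,M_0,T)$ we obtain the augmented cochain complex of a simplex. Averaging over the first vertex is a contracting homotopy, and it preserves equivariance and (\ref{growth}). Finally, the kernel of the map to $\mc C^0$ consists of the germs having no term with $\mu(T)=l$.
\end{proof}

\section{Partially ample boundary}\label{sec2}

We begin with a uniform form of the passage from partial ampleness to low degree vanishing.

\begin{lemma}\label{retract}
Let $Z$ be a projective variety of dimension $d$, with an effective $q$-ample Cartier divisor $B$, a very ample line bundle $A$ and a line bundle $N$. Let $a_0\geq1$. There is $c\geq1$ with the following property. Let $\mc G$ be a bounded complex of analytic $\mc O_Z$-modules with $\mb H^j(Z,\mc G\otimes A^{-a})=0$ for $j<d$ and $a\geq a_0$. If $t\geq\max(1,|k|)$ and $t'\geq ct$, then
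$$\mb H^j(Z,\mc G\otimes N^k(-t'B))\to\mb H^j(Z,\mc G\otimes N^k(-tB))$$
is zero for $j<d-q$.
\end{lemma}
\begin{proof}
We use Castelnuovo--Mumford regularity with respect to $A$ \cite[\S1.8]{Laz}. Let $\mc O_Z$ be $R$-regular, with $R\geq1$. If $\mc F$ is $s$-regular, the kernel of the surjection $H^0(\mc F\otimes A^s)\otimes A^{-s}\to\mc F$ is $(s+R)$-regular. So $\mc F$ has a left resolution whose $i$-th term is a sum of copies of $A^{-s-iR}$.

By Totaro's theorem \cite[\S6]{Tot}, there is $c_1$ with $H^i(Z,A^{-s}(t'B))=0$ for $i>q$, $s\geq1$ and $t'\geq c_1s$. After enlarging $c_1$, the resolution gives the same vanishing for every $s$-regular sheaf in place of $A^{-s}$.

Put $E=N^k(-tB)$ and $E'=N^k(-t'B)$. By Fujita's vanishing theorem, $E$ and $N^{-k}$ have regularity $O(t)$. Resolve $E$ by sums $P_i$ of copies of $A^{-s-iR}$, with $a_0\leq s=O(t)$. Let $P$ be the complex $P_q\to\cdots\to P_0$ in degrees $-q,\dots,0$, and let $Q$ be the image of $P_{q+1}$ in $P_q$. There is a distinguished triangle $P\to E\to Q[q+1]$.

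For large $c$, we have $H^i(Z,P_i\otimes E'^{-1})=0$ for $q<i\leq d$. Hence $H^{q+1}(Z,Q\otimes E'^{-1})=0$, and $E'\to E$ factors through $P$ in the derived category. But $\mb H^j(Z,\mc G\otimes P)=0$ when $j+q<d$.
\end{proof}

For the next two lemmas, fix $F\neq D$ with $r_F\geq1$, and put $d=\dim F$. Let $Y_F$, $B_F$, $A_F$ be the objects of Section \ref{sec1} for $X_F$. Let $\sigma$ be the canonical section of $\mc O(B_F)$, with a continuous metric such that $|\sigma|<1/2$.

Let $\omega_0$ be the curvature of the invariant metric on $K_{X_F}$, and let $\omega_A$ be a Fubini--Study form of $A_F$. Then $\omega=\omega_0+\omega_A$ is a complete K\"ahler metric on $X_F$. Let $\exp\psi$ be the ratio of the invariant metric on $K_{X_F}$ to a Fubini--Study metric on its extension to $X_F^*$. Then
$$\sqrt{-1}\partial\bar\partial\psi=\theta-\omega_0,$$
where $\theta$ has continuous local potentials on $X_F^*$ and is bounded by a multiple of $\omega_A$. The invariant metric on the logarithmic tangent bundle of a smooth toroidal compactification has logarithmic growth, as does its inverse \cite[\S3]{Mum}. Therefore
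\begin{align}\label{log}
\exp|\psi|\ \text{ and }\ \omega^d/\omega_0^d\ \text{ are }\ O(|\sigma|^{-\epsilon})\ \text{ for every }\epsilon>0.
\end{align}

By Lemma \ref{curv}, we can fix $\beta$ such that the curvature of every $\mc V_M$ lies between $-(\beta-2)\omega_0$ and $(\beta-2)\omega_0$. Let $\mc H_t$ be the sheaf on $X_F^*$ of holomorphic sections $f$ of $\mc V_M$ for which $\|f\|^2|\sigma|^{-2t}\exp(\beta\psi)\omega_0^d$ is locally integrable. We abbreviate $\mc J_m=\mc J_m(F,M)$.

\begin{lemma}\label{compare}
\begin{itemize}
\item[(i)] For each $\kappa$ there is $\epsilon>0$ such that $\mc J_m\subset\mc H_t$ whenever $m\leq\mu(M)$, $|M|\leq\kappa m$ and $t\leq\epsilon m-1$.
\item[(ii)] $\mc H_{l+1}\subset\mc J_l$ for $1\leq l\leq\mu(M)$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Each of the finitely many components of $B_F$ is given by a ray $\mb R_+\bar\xi$, with $F'<F$ and $\xi$ as in the last sentence of B5). On $\mb R\times\Lie W_F$ consider the rational quadratic map
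$$Q(a,v)=a^2\xi+a[v,\xi]+\tfrac12[v,[v,\xi]].$$
For $a\neq0$ it equals $a^2\Ad(\exp(v/a))\xi$. It takes values in $U_{F'}$, because $W_F$ normalizes $F'$, and $Q(0,v)\in U_F$. After scaling $\xi$, choose a rational lattice $V\subset\Lie W_F$ with $Q(\mb Z\times V)\subset\Lambda_{F'}$. Then $Q(a,v)\in\Sigma_{F'}$ for $a\in\mb Z\setminus\{0\}$ and $v\in V$.

Let $T$ extend $M$, with $\mu(T)\geq m$. The quadratic form $h=\la T,Q\ra$ is positive semidefinite, and $h(0,v)\leq c\kappa m|v|^2$. By Dirichlet's approximation theorem, there is $N=N(\kappa)$ with the following property: for each real $v$ there are an integer $1\leq a\leq N$ and $v'\in V$ with $c\kappa|v'-av|^2\leq1/4$. Then
$$\sqrt m\leq\sqrt{h(a,v')}\leq a\sqrt{h(1,v)}+\sqrt{h(0,v'-av)}\leq N\sqrt{h(1,v)}+\tfrac12\sqrt m.$$
Thus
\begin{align}\label{deep}
\la T,\Ad(w)\xi\ra\geq m/(4N^2)\qquad\text{for all }w\in W_F.
\end{align}

Let $f$ be a local section of $\mc J_m$. Near a point of the open stratum of our component, $X_F$ is covered by the points $x+is\bar\xi$, with $s\geq0$ and $x$ in a compact subset of $\pi_FN_F(O,\rho)$. There $|\sigma|$ is comparable to $\exp(-c's)$, with $c'>0$ depending only on the component. The slice $\{1\}\times F\times\{0\}$ is complex and $G_F^h$-stable, so
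$$(w,x+is\bar\xi,0)=(w,x,0)+is\Ad(w)\xi.$$
Let $w$ run over a compact fundamental set. Normal convergence of (\ref{FJ}) and (\ref{deep}) give $\|f\|=O(|\sigma|^{\epsilon m})$ near this point, with $\epsilon=\epsilon(\kappa)>0$.

If $z$ is a local equation of $B_F$, then $\log\|f\|-\epsilon m\log|z|$ is plurisubharmonic off $B_F$. We have shown that it is locally bounded above outside an analytic set of codimension at least two. Since $Y_F$ is normal, it extends to a plurisubharmonic function \cite{GR}. So $\|f\|=O(|\sigma|^{\epsilon m})$ locally everywhere. Now (i) follows from (\ref{log}) and the finiteness of $\int\omega_0^d$.

(ii) Let $f$ be a germ of $\mc H_{l+1}$ at a boundary point $\tau\in F'$. By (\ref{log}), $\|f\|^2|\sigma|^{-2l}\omega_0^d$ is integrable near $\tau$. Let $\varphi_T\neq0$ in (\ref{FJ}), and let $\eta\in\Sigma_{F'}$. We must show that $\la T,\eta\ra\geq l$. This is clear if $\eta\in U_F$.

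Otherwise, $\bar\eta$ is a nonzero lattice vector in a cone of the fan of $Y_F$. Let $\mc K$ be a compact subset of $D\cap N_F(O,\rho)$, with $O$ small and $\rho$ large. In toroidal coordinates we see that $|\sigma|=O(\exp(-2\pi s))$ on the image of $\mc K+is\eta$.

By the Schwarz lemma, $\mc K+is\eta$ stays within invariant distance $O(\log s)$ of a fixed point of $D$. Hence the following are bounded on this set by a power of $s$: the size of $u=\Phi_F$, the number of points in one $\Gamma_F$-orbit, and the density, with respect to $dw\,\omega_0^d\,du$, of a volume form invariant under $U_{F',\mb C}$. Also $|f(w,x,u)|\leq|f(w,x,0)|$ for $u\in C_F$. The mean value inequality on the translates of a slightly larger compact set now gives
$$\sup_{\mc K+is\eta}|f|=O(s^c\exp(-2\pi ls))$$
for some $c$. The function $\varphi_T$ is a Fourier coefficient of $f$ over the torus $U_{F'}/\Lambda_{F'}$, so it obeys the same bound. Since $\varphi_T(x+is\eta)=\varphi_T(x)\exp(-2\pi s\la T,\eta\ra)$, we get $\la T,\eta\ra\geq l$.
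\end{proof}

\begin{lemma}\label{zero}
Suppose that $B_F$ is $(d-r_F)$-ample. For each $\kappa$ there are $0<\delta<1$ and $c$ such that
$$H^j(X_F^*,\mc J_m\otimes L^k)\to H^j(X_F^*,\mc J_{\lceil\delta m\rceil}\otimes L^k)$$
is zero whenever $j<r_F$, $c(1+|k|)\leq m\leq\mu(M)$ and $|M|\leq\kappa m$.
\end{lemma}
\begin{proof}
Let $\mc A_+$ and $\mc A_-$ be the complexes of sheaves on $Y_F$ of $\mc V_M$-valued $(0,j)$-forms on $X_F$ which, together with their $\bar\partial$, are square integrable locally on $Y_F$. Pointwise norms are taken with $\omega$. The measures are $\exp(\beta\psi)\omega_0^d$ for $\mc A_+$ and $\exp(-\beta\psi)\omega^d$ for $\mc A_-$. These sheaves are fine because $\omega\geq\omega_A$. By (\ref{log}),
$$\mc A_+(-B_F)\subset\mc A_-,\qquad \mc A_-(-B_F)\subset\mc A_+.$$

For $t\geq1$, the direct image of $\mc A_+(-tB_F)$ on $X_F^*$ resolves $\mc H_t$. Indeed, over a small Stein open set we have $\mc O(-B_F)\cong A_F$, and we can remove $\theta$ by a bounded weight. Our forms are then $(d,j)$-forms with values in $\mc V_M\otimes K_{X_F}^{-1}\otimes A_F^t$, whose weighted curvature is a scalar form at least $\omega_0+t\omega_A\geq\omega$. The part of the Stein set in $X_F$ carries a complete K\"ahler metric, so the $L^2$ existence theorem \cite[Chapter VIII, Theorem 6.1]{Dem} applies.

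On the other hand, $\mc V_M\otimes A_F^{-a}$, with the weight $\exp(-\beta\psi)$, has curvature at most $-2\omega_0+\beta\theta-a\omega_A$. This is at most $-\omega$ for $a\geq a_0$, with $a_0$ independent of $M$. Since $\omega$ is complete, the Bochner--Kodaira inequality for the dual bundle and the Hodge star give
$$\mb H^j(Y_F,\mc A_-\otimes A_F^{-a})=0,\qquad j<d,\quad a\geq a_0.$$
Hence Lemma \ref{retract} applies to $\mc A_-$, with a constant $c_1$ independent of $M$.

Take $\epsilon<1$ as in Lemma \ref{compare}, and put $\delta=\epsilon/(2c_1)$, $l=\lceil\delta m\rceil$ and $t=\lfloor\epsilon m\rfloor-1$. If $c$ is large, then $|k|\leq l+2$ and $t-1\geq c_1(l+2)$. We have $\mc J_m\subset\mc H_t\subset\mc H_{l+1}\subset\mc J_l$. The middle inclusion is resolved by
$$\mc A_+(-tB_F)\subset\mc A_-(-(t-1)B_F)\subset\mc A_-(-(l+2)B_F)\subset\mc A_+(-(l+1)B_F).$$
After twisting by $L^k$, the second of these maps is zero on $\mb H^j$ for $j<r_F$, by Lemma \ref{retract}.
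\end{proof}

\begin{prop}\label{van}
Suppose that $B_F$ is $(\dim F-r_F)$-ample for all $F\neq D$ with $r_F\geq1$. For each $\kappa$ there is $c$ such that the following hold for all $(m,\kappa)$-balanced pairs $(F,M)$, all $k$ with $m\geq c(1+|k|)$, and all $j<r_F$.
\begin{itemize}
\item[(i)] If $m<\mu(M)$, then $H^j(X^*,\mc J_{m+1}(F,M)\otimes L^k)\to H^j(X^*,\mc J_m(F,M)\otimes L^k)$ is injective.
\item[(ii)] If $F\neq D$, then $H^j(X^*,\mc J_m(F,M)\otimes L^k)=0$.
\end{itemize}
\end{prop}
\begin{proof}
We use induction on $r_F$, for all $\kappa$ at once. There is nothing to prove if $r_F=0$.

By (ii) for smaller ranks, the sheaves of Proposition \ref{res} satisfy $H^i(X^*,\mc C^p\otimes L^k)=0$ for $i+p<r_F-1$. So $(\mc J_m/\mc J_{m+1})\otimes L^k$ has no cohomology in degrees less than $r_F-1$. This proves (i).

For (ii), Lemma \ref{red}(iii) lets us assume that $F$ belongs to a fixed finite set and that $|M|\leq\kappa'm$. By Lemma \ref{zero}, the map to $H^j(X^*,\mc J_{\lceil\delta m\rceil}\otimes L^k)$ is zero. For $\delta m\leq l<m$, the pair $(F,M)$ is $(l,\kappa/\delta)$-balanced. After enlarging $c$, assertion (i) shows that the same map is injective.
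\end{proof}

The next lemma passes from a growth estimate to vanishing.

\begin{lemma}\label{dmod}
If $\dim H^i(X,K_X\otimes L^{-k})=O(k^n)$ as $k\to+\infty$ for all $i>n-r$, then $\cd X\leq n-r$.
\end{lemma}
\begin{proof}
If $n=1$, then $X$ is affine. So let $n\geq2$, and suppose that $h=\cd X>n-r$. On quasi-coherent algebraic left $\mathscr D_X$-modules, consider the functor
$$\mc M\mapsto\mb H^{n+h}(X,\Omega_X^\bullet\otimes\mc M).$$
It commutes with direct sums. It is right exact, because the hypercohomology vanishes in higher degrees. Its linear dual therefore takes colimits to limits, and such a functor on a Grothendieck category is representable \cite[Tag 07D7]{St}. We obtain a $\mathscr D_X$-module $\mc N=\mc N_X$ with
\begin{align}\label{rep}
\Hom_{\mathscr D}(\mc M,\mc N)=\mb H^{n+h}(X,\Omega_X^\bullet\otimes\mc M)^*.
\end{align}
Taking $\mc M=\mathscr D_X\otimes_{\mc O}\mc F$ gives $\Hom_{\mc O}(\mc F,\mc N)=H^h(X,K_X\otimes\mc F)^*$. Thus $\mc N\neq0$, and $\dim H^0(X,\mc N\otimes L^k)=O(k^n)$.

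We first show that $\mc N$ is holonomic. Cover $X$ by affine sets $X_s=\{s\neq0\}$, with $s\in H^0(X,L^a)$, having \'etale coordinates $z:X_s\to\mb A^n$. The spaces $V_k=s^{-k}H^0(X,\mc N\otimes L^{ak})$ form an exhaustive increasing filtration of $\mc N(X_s)$, with $\dim V_k=O(k^n)$. The functions $z_i$ and the vector fields $\partial/\partial z_i$ have poles of bounded order along $s=0$. So they map $V_k$ into $V_{k+c}$ for a fixed $c$. By Bernstein's lemma \cite[Chapter 1, Theorem 5.4]{Bj}, a module over the Weyl algebra with such a filtration is finitely generated and holonomic. The restriction of $\mc N$ to $X_s$ is a quotient of $z^*z_*\mc N$, so it is holonomic too.

Let $Z\subsetneq X$ be the smallest closed set off which $\mc N$ is $\mc O$-coherent. If $f:X'\to X$ is finite \'etale and surjective, then $\cd X'=h$ \cite[Proposition 1.1]{Har1}. The functor $f_*$ is left adjoint to $f^*$ and preserves de Rham cohomology, so (\ref{rep}) gives $f^*\mc N_X\cong\mc N_{X'}$. Apply this to the two projections of the Hecke correspondence of $g\in G(\mb Q)\cap G(\mb R)^+$. It follows that the preimage of $Z$ in $D$ is invariant under $g$. These elements are dense in $G(\mb R)^+$, so $Z$ is empty. Thus $\mc N$ is a vector bundle with an integrable connection.

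The variety $X^*$ is normal, and its boundary has codimension at least two \cite{BB}. Regularity of a connection can be tested along the boundary divisors of any normal compactification \cite[II, Th\'eor\`eme 4.1]{Del}. Hence $\mc N$ is regular. By the comparison theorem \cite[II, Th\'eor\`eme 6.2]{Del}, its de Rham cohomology is the cohomology of $\Gamma$ in the monodromy representation. This vanishes in degree $n+h>2n-r$ by Theorem \ref{thmBS}. Then (\ref{rep}) gives $\Hom_{\mathscr D}(\mc N,\mc N)=0$, a contradiction.
\end{proof}

We can now prove Theorem \ref{thmB}, for the compactification of Section \ref{sec1}.

\begin{thm}\label{main}
The divisor $B$ on $Y$ is $(n-r)$-ample, and $\cd X\leq n-r$.
\end{thm}
\begin{proof}
We use induction on $r$. By B3), the hypothesis of Proposition \ref{van} holds; it is empty when $r=1$. Apply part (i) of that proposition to $(D,0)$, and use (\ref{ideal}), GAGA and (\ref{dual}). We find an integer $c$ such that, for $i>n-r$ and $t\geq c(1+|k|)$, the map
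\begin{align}\label{onto}
H^i(Y,K_Y\otimes L^{-k}(tB))\to H^i(Y,K_Y\otimes L^{-k}((t+1)B))
\end{align}
is surjective. The direct limit of these spaces is $H^i(X,K_X\otimes L^{-k})$. For $k\geq1$, it is thus a quotient of $H^i(Y,K_Y\otimes(L^{-1}(2cB))^k)$, which has dimension $O(k^n)$. Lemma \ref{dmod} gives $\cd X\leq n-r$.

The direct limit is therefore zero. The spaces in (\ref{onto}) are finite dimensional and the maps are onto, so
\begin{align}\label{test}
H^i(Y,K_Y\otimes L^{-k}(tB))=0,\qquad i>n-r,\quad t\geq t_0(k).
\end{align}

Let $q$ be the least integer such that $B$ is $q$-ample, and suppose that $q>n-r$. Call a coherent sheaf $\mc F$ \emph{good} if $H^q(Y,\mc F(tB))=0$ for $t\gg0$. Extensions of good sheaves are good. So are quotients, since $B$ is $q$-ample. By (\ref{test}), all the sheaves $K_Y\otimes A^{-k}$ are good.

Since $K_Y$ has full support, $\mc{H}om(K_Y,\mc F)\neq0$ for every nonzero coherent $\mc F$. So $\mc F$ receives a nonzero map from some $K_Y\otimes A^{-k}$, and has a nonzero good subsheaf. Applying this to the quotient by a maximal good subsheaf, we see that every coherent sheaf is good. This contradicts the minimality of $q$.
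\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $G$ and $\Gamma$ be arbitrary. Finite surjective morphisms preserve $\cd$ \cite[Proposition 1.1]{Har1}. So we may assume that $\Gamma$ is a product of neat subgroups of the $\mb Q$-simple factors of $G$. The upper bound holds for each factor of $X$: it is trivial in rank zero, and otherwise it is Theorem \ref{main}. By the K\"unneth formula, exterior products of line bundles have no cohomology in degrees greater than $n-r$. Every coherent sheaf has a left resolution by sums of such bundles. Hence $\cd X\leq n-r$.

For the lower bound we follow the method used for moduli of curves in \cite{FP}. If $r=0$, then $X$ is projective, so let $r\geq1$. The chambers of an apartment of the Tits building are finitely many distinct rational points of a flag variety. They remain distinct modulo a large prime. So we may shrink $\Gamma$ until they are pairwise inequivalent. The class of the apartment then has nonzero image in the vector space spanned by the $\Gamma$-orbits of chambers. Thus the dualizing module has nonzero complex coinvariants, and $H^{2n-r}(X,\mb C)\neq0$ by Theorem \ref{thmBS}. The algebraic de Rham spectral sequence $H^i(X,\Omega_X^p)\Rightarrow H^{p+i}(X,\mb C)$ has $p\leq n$, so $\cd X\geq n-r$.
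\end{proof}

\section{Applications}\label{sec3}

Our first application rests on the following duality theorem of R. Hartshorne.

\begin{thm}[{\cite[Chapter III, Theorem 3.4]{Har2}}]
Let $\o X$ be a smooth projective variety of dimension $n$, let $X\subset\o X$ be open, and let $\widehat X$ be the completion along $\o X\setminus X$. Then $\cd X<s$ if and only if, for every vector bundle $E$, the map $H^j(\o X,E)\to H^j(\widehat X,\widehat E)$ is bijective for $j<n-s$ and injective for $j=n-s$.
\end{thm}

\begin{proof}[Proof of Corollary \ref{corA}]
By Theorem \ref{thmA}, we may take $s=n-r+1$, and no smaller value.

Following \cite{BR2}, we mean by a formal modular form a section of $L^k$ on the completion of $X^*$ along its boundary. Choose $\o X$ with a morphism $p:\o X\to X^*$. Since $p_*\mc O_{\o X}=\mc O_{X^*}$, pullback identifies the sections of $L^k$ on the two varieties. By the theorem on formal functions, it also identifies the sections on their completions. The last assertion is therefore the case $j=0$.
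\end{proof}

This needs no assumption on the level or on the type of the domain. By taking for $E$ the canonical extension of an automorphic bundle, it also covers vector valued forms.

The second application uses Theorem \ref{thmB}, because $q$-ampleness can be checked on finitely many cohomology groups. A very ample line bundle on a variety of dimension $n$ is \emph{Koszul-ample} if its section ring is $2n$-Koszul. This condition is open in families, and it holds for high powers of any ample bundle \cite[\S1]{Tot}.

\begin{thm}[{Totaro \cite[\S5]{Tot}}]\label{thmT}
Let $Z$ be a projective variety of dimension $n$ in characteristic $p>0$, and let $A$ be Koszul-ample. Suppose that a line bundle $N$ satisfies $H^{q+i}(Z,N\otimes A^{-n-i})=0$ for all $i\geq1$. Then $H^i(Z,\mc F\otimes N^{p^s})=0$ for every coherent $\mc F$, all $i>q$ and all $s\gg0$.
\end{thm}

\begin{proof}[Proof of Corollary \ref{corB}]
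A projective variety of dimension $d$ has $\cd=d$, so a complete subvariety of $X$ has dimension at most $\cd X$.

Choose a model of $X$ over a finitely generated subring $R\subset\mb C$. The second assertion means that $\cd\leq n-r$ for all geometric fibers of positive characteristic over a dense open subset of $\operatorname{Spec}R$. We may enlarge $R$. Finite covers and products spread out, so we may assume that we are in the situation of Theorem \ref{thmB}.

Choose a Koszul-ample $A$ on $Y$, and then $t$ such that $N=\mc O(tB)$ satisfies the vanishing conditions of Theorem \ref{thmT} with $q=n-r$. By semicontinuity, these conditions persist over a dense open set. On a fiber, the cohomology of a coherent sheaf $\mc F$ over the complement of $B$ is the direct limit of the cohomology of $\mc F\otimes N^{p^s}$. It vanishes in degrees greater than $n-r$ by Theorem \ref{thmT}.
\end{proof}

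For moduli of abelian varieties, the bound on complete subvarieties is due to G. van der Geer \cite{vdG}. In positive characteristic it is attained there by the locus of $p$-rank zero.

Two stronger statements are not decided by our method: whether $\mc O(B)$ has a metric whose curvature has $r$ positive eigenvalues everywhere, and whether $X$ is a union of $n-r+1$ affine open sets.

\end{document}
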